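# Purity and parity for spherical varieties and their loop spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the intersection complexes of Borel orbit closures in any complex spherical variety, with any equivariant coefficients, are pointwise pure, of Tate type, and zero in odd degrees. We prove the same for Iwahori orbit closures in the loop space of any smooth affine spherical variety. We deduce a Kazhdan–Lusztig basis with positivity for every spherical variety, the Soergel–Lunts formality conjecture for spherical varieties, and a recursion for the Kazhdan–Lusztig polynomials of Renner monoids.

## 1. Introduction

Let $G$ be a connected complex reductive group with Borel subgroup $B$. If $B$ has finitely many orbits on a $G$-variety $X$, the Hecke algebra of $G$ acts on a module spanned by the orbits and their equivariant local systems [MS]. For a reductive monoid the orbits are indexed by the Renner monoid, and this module underlies the monoid Hecke algebra studied by Solomon, Putcha and Godelle [Go].

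The basic question is whether such a module has a Kazhdan–Lusztig basis that computes local intersection cohomology. This requires pointwise purity and parity vanishing. We prove both in general.

We use mixed Hodge modules [Sa]. An equivariant $\mathbb Q$-local system $\mathcal L$ on an orbit $Y$ has finite monodromy, and we give it Hodge type $(0,0)$. We normalize the intersection complex $\mathrm{IC}(Y,\mathcal L)$ of $\overline Y$ to restrict to $\mathcal L$ **in degree $0$**.

**Theorem A.** *Let $X$ be a $G$-variety with finitely many $B$-orbits. For every $B$-orbit $Y$, every equivariant local system $\mathcal L$ on $Y$, and every $x\in X$,*
$$
\mathcal H^i\,\mathrm{IC}(Y,\mathcal L)_x\ \text{ is zero for odd } i,\ \text{ and a sum of copies of }\mathbb Q(-i/2)\text{ for even } i. \tag{1}
$$

For $X=G/H$, this covers all orbit closures of any spherical subgroup $H$ on the flag variety.

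Put $\mathfrak o=\mathbb C[[t]]$ and $F=\mathbb C((t))$. Let $I\subset G(\mathfrak o)$ be the Iwahori subgroup attached to $B$.

**Theorem B.** *Let $X$ be a smooth affine spherical $G$-variety, with open $G$-orbit $X^\bullet$ and loop space $LX$. Then (1) holds for every $I$-orbit $Y\subset X^\bullet(F)$, every equivariant local system $\mathcal L$ on $Y$, and every $x\in X(F)$.*

This includes closures of $G(\mathfrak o)$-orbits, which are the basic objects of local relative Langlands duality [BZSV].

**Previous results.**

- Purity and parity are due to Kazhdan–Lusztig for Schubert varieties [KL] and to Lusztig–Vogan for symmetric varieties [LV].
- Mars and Springer [MS] set up the Hecke module for all spherical varieties. They gave a geometric proof in the symmetric case using contracting slices.
- Brion and Joshua proved odd vanishing for closures of **$G$-orbits** in spherical varieties [BJ1]. They also gave an algorithm for reductive varieties [BJ2].
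- Springer treated Borel orbits in wonderful group compactifications [Sp].
- Chen and Yi proved purity and parity for loop spaces of symmetric varieties [CY1, CY2], working $\ell$-adically. Some other families have been treated by constructing slices, for example in [TY].

The introduction of [CY1] singles out purity and positivity as the results whose proofs do not extend to general spherical varieties, because the slices depend on an involution. To my knowledge, Theorems A and B were open.

**Method.** We do not construct a slice at every orbit. We show that purity of all intersection complexes along an orbit passes *downward* in the weak order (Proposition 2.3). Slices are then needed only at orbits sufficiently high in that order, where they are easy to find. A separate induction proves the Tate property.

Descending induction in the weak order was used by Brion for rational singularities [Br2]. Deducing parity from purity and the Tate property is standard; see [MS, Vi].

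## 2. One simple reflection

### 2.1. Standard facts

Call a mixed Hodge structure *Tate* if all its simple subquotients have the form $\mathbb Q(n)$. This property is stable under subquotients and extensions. Call a stalk *pure* if its $i$-th cohomology is pure of weight $i$ for all $i$. Statement (1) says exactly that the stalk is pure and Tate.

Besides the decomposition theorem, we use three standard facts.

**(H1)** The group $\mathcal H^i\mathrm{IC}(Y,\mathcal L)_x$ has weights $\le i$. For $i>0$, the support of $\mathcal H^i\mathrm{IC}(Y,\mathcal L)$ has dimension $<\dim Y-i$.

**(H2)** Suppose $\mathbb G_m$ contracts an affine variety $S$ to a point $x$, and $Y\subset S$ is smooth and $\mathbb G_m$-stable. Then $R\Gamma(S,\mathrm{IC}(Y,\mathcal L))\cong \mathrm{IC}(Y,\mathcal L)_x$. The left side has weights $\ge0$, so the stalk is pure.

**(H3)** An admissible variation of mixed Hodge structure with finite monodromy is constant on any connected finite étale cover that trivializes its local system.

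Fact (H3) has two consequences. Let $\mathcal V$ be a variation on an orbit $O$, with fibre $E$ and equivariant underlying local system.

- $\mathcal V$ is a summand of $\mathcal R_O\otimes E$. Here $\mathcal R_O$ corresponds to the regular representation of the component group of the stabilizer.
- If the acting group is connected and solvable and $E$ is Tate, then $H^*_c(O,\mathcal V)$ is Tate. Indeed, the trivializing cover has the form $\mathbb A^a\times\mathbb G_m^b$.

### 2.2. The projective line through a point

Let $s$ be a simple reflection and $P_s\supset B$ its minimal parabolic subgroup. Put $C=B\backslash P_s\cong\mathbb P^1$.

Fix a point $x$ of a $B$-orbit $O$. The map $Bp\mapsto Bpx$ identifies the orbits of the stabilizer $(P_s)_x$ on $C$ with the $B$-orbits in $P_sx$. So there is a dense orbit $C^\circ\subset C$. Its complement $D$ has at most two points, since an infinite subgroup of $\mathrm{PGL}_2$ preserves it.

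Let $s*O$ be the $B$-orbit corresponding to $C^\circ$. It is dense in $P_sO$. We say that $s$ *raises* $O$ if $s*O\ne O$; the base point of $C$ then lies in $D$. The raising has *type U* if $|D|=1$. See [Kn, Br2].

Let $\mathcal F=\mathrm{IC}(Y,\mathcal L)$. Its pullback under $(p,x)\mapsto px$ descends to an intersection complex $\widetilde{\mathcal F}$ on $C\times X$. Let $\pi:C\times X\to X$ be the projection, and put
$$\mathcal K=\pi_*\widetilde{\mathcal F}.$$
This complex is $P_s$-equivariant and pure of weight $0$. In particular, its stalks along $O$ and $s*O$ are isomorphic. Restriction to $C\times\{x\}$ gives an exact sequence
$$
H^i_c(C^\circ,\widetilde{\mathcal F})\to \mathcal H^i(\mathcal K)_x\to\bigoplus_{d\in D}\mathcal H^i(\widetilde{\mathcal F})_d\to H^{i+1}_c(C^\circ,\widetilde{\mathcal F}). \tag{2}
$$
If $s$ raises $O$, then $\mathcal H^i(\mathcal F)_x$ is a summand of the third term.

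**Lemma 2.1.** *Let $E^j$ be the stalk of $\mathcal H^j\mathcal F$ along $s*O$. Then $H^n_c(C^\circ,\widetilde{\mathcal F})$ has a filtration whose quotients are subquotients of*
$$E^n,\qquad E^{n-1},\qquad E^{n-2}(-1).$$
*The first does not occur if $D\neq\emptyset$. The second does not occur if $|D|\le1$. The analogous statement holds for each direct summand of $\widetilde{\mathcal F}$.*

*Proof.* Use the spectral sequence with terms $H^p_c(C^\circ,\mathcal H^j\widetilde{\mathcal F})$. The curve $C^\circ$ is $\mathbb P^1$, $\mathbb A^1$ or $\mathbb G_m$. By (H3), the coefficients become constant on a finite cover isomorphic to the same curve. Now $H^2_c=\mathbb Q(-1)$ in all three cases. The only other nonzero groups are $H^0(\mathbb P^1)=\mathbb Q$ and $H^1_c(\mathbb G_m)=\mathbb Q$. ∎

**Lemma 2.2.** *There is a decomposition*
$$\mathcal K\cong\bigoplus_j\mathrm{IC}(O_j,\mathcal V_j)[-k_j],\qquad k_j\ge0,\quad s*O_j=O_j,$$
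*where $\mathcal V_j$ is a variation of weight $k_j$ with equivariant underlying local system. Moreover:*

*(a) If $k_j=0$, then $O_j=s*Y$.*

*(b) If $\mathcal H^n\mathcal F$ is Tate along $O_j$ for all $n<k_j$, then $\mathcal V_j$ has Tate fibres.*

*Proof.* The decomposition theorem and $P_s$-equivariance give the form of the decomposition. For the remaining claims, consider a simple summand $\mathcal M$ of $\widetilde{\mathcal F}$, with irreducible support $Z$. By [BBD, 4.2.6], either $\mathcal M$ is a pullback under $\pi$, or $\pi_*\mathcal M[\dim Z]$ is perverse.

If $\mathcal M=\pi^*\mathcal N$, then $\pi_*\mathcal M=\mathcal N\oplus\mathcal N(-1)[-2]$. The generic local system of $\mathcal N$ lives on $s*Y$ and has type $(0,0)$. The claims follow in this case.

In the other case, a summand of $\pi_*\mathcal M$ with support $Z'$ has shift $k=\dim Z-\dim Z'\ge0$.

If $k=0$, then $Z'=\pi(Z)$ and $Z\to Z'$ is generically finite. So the generic local system lives on $s*Y$ and has type $(0,0)$.

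If $k>0$, then $\dim\operatorname{supp}\mathcal H^k\mathcal M<\dim Z'$ by (H1). Hence $\mathcal H^k\mathcal M$ vanishes on $C\times\{z\}$ for general $z\in Z'$. By (2) and Lemma 2.1 for $\mathcal M$, the group $\mathcal H^k(\pi_*\mathcal M)_z$ is built from subquotients of $E^{k-1}$ and $E^{k-2}(-1)$, with stalks taken along $O_j$. This group contains the fibre of $\mathcal V_j$, which proves (b). ∎

Call an orbit $O$ *pure* if **every** $\mathrm{IC}(Y,\mathcal L)$ has pure stalks along $O$.

**Proposition 2.3.** *If $s*O$ is pure, then $O$ is pure.*

*Proof.* We may assume that $s$ raises $O$. Let $\mathcal F=\mathrm{IC}(Y,\mathcal L)$ and $x\in O$.

By Lemma 2.2 and (H3), $\mathcal K$ has pure stalks along $s*O$. Therefore $\mathcal H^i(\mathcal K)_x$ is pure of weight $i$.

By Lemma 2.1, $H^{i+1}_c(C^\circ,\widetilde{\mathcal F})$ is built from subquotients of $E^i$ and $E^{i-1}(-1)$. These have weights $i$ and $i+1$.

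Sequence (2) now shows that $\mathcal H^i(\mathcal F)_x$ has weights $\ge i$. By (H1) it has weights $\le i$. ∎

## 3. Proof of Theorem A

The normalization of $\overline{GY}$ is finite over $\overline{GY}$ and is an isomorphism over $GY$. So we may assume that $X$ is normal and irreducible, that is, spherical.

We need slices only for $G$-orbits. Such slices are known (compare [BJ1]). We include the form we use.

**Lemma 3.1.** *Let $O$ be the open $B$-orbit in a $G$-orbit, and let $X_0$ be the union of the $B$-orbits whose closures contain $O$. There are $x\in O$ and an irreducible affine $B_x$-stable subvariety $S\ni x$ such that:*

*(a) $X_0$ is open and $X_0\cong B\times^{B_x}S$;*

*(b) some $\mathbb G_m$-action contracts $S$ to $x$ and preserves each $B_x^0$-orbit.*

*Proof.* The local structure theorem [Ti, §15] gives a parabolic subgroup $P=P_u\rtimes L\supset B$ and an isomorphism $P_u\times Z\cong X_0$ onto the open set $X_0$. Here $Z$ is an affine spherical $L$-variety with closed orbit $Z\cap O=Lx$, and $L_x\supset[L,L]$.

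Luna's slice theorem gives $Z\cong L\times^{L_x}S$, where $x$ is the only closed $L_x$-orbit in $S$. The variety $S$ is normal and connected, hence irreducible. Since $B\cap L$ is transitive on $L/L_x$, we get (a).

For (b), assume $S\neq\{x\}$. It is a spherical variety for $H=L_x^0$, which has Borel subgroup $B_x^0$. Write $\mathbb C[S]=\bigoplus_{\chi\in\Gamma}V_\chi$, and let $\Sigma$ be the set of spherical roots. We use the following facts [Br1, Ti]:

- $V_\chi V_{\chi'}$ involves only highest weights in $\chi+\chi'-\mathbb Q_{\ge0}\Sigma$.
- Invariant valuations are $\le0$ on $\Sigma$.
- The elements of $\Sigma$ are nonnegative combinations of simple roots, and distinct elements have nonpositive inner product.

Take an invariant valuation $v$ centred at $x$, for instance from the normalized blow-up of $x$. For $\chi\ne0$ the module $V_\chi$ vanishes at $x$, so $v(\chi)>0$.

Suppose $\chi\in\Gamma\cap\mathbb Q\Sigma$. Write $\chi=\chi_+-\chi_-$, where $\chi_\pm$ are nonnegative combinations of disjoint subsets of $\Sigma$. Since $\chi$ is dominant,
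$$(\chi_-,\chi_-)=(\chi_+,\chi_-)-(\chi,\chi_-)\le0.$$
Thus $\chi=\chi_+$, so $v(\chi)\le0$ and $\chi=0$.

The cone spanned by $\Gamma$ is therefore strictly convex and meets $\mathbb Q\Sigma$ only in $0$. Choose an integral linear form that vanishes on $\Sigma$ and is positive on $\Gamma\setminus\{0\}$. It defines a positive $H$-invariant grading of $\mathbb C[S]$. The resulting $\mathbb G_m$-action contracts $S$ to $x$. It permutes the finitely many $B_x^0$-orbits, so it preserves each. ∎

We now prove, by descending induction on $\dim O$, that every $\mathcal F=\mathrm{IC}(Y,\mathcal L)$ is pure and Tate along $O$.

**Case 1: some $s$ raises $O$.** Purity follows from Proposition 2.3.

Consider a summand in Lemma 2.2 whose support contains $s*O$. Then $\dim O_j>\dim O$, so $\mathcal F$ is Tate along $O_j$ by induction. By Lemma 2.2(b), $\mathcal V_j$ is Tate. By (H3) and induction, the summand is Tate along $s*O$.

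Hence $\mathcal K$ is Tate along $s*O$, and so along $O$. By induction $\mathcal F$ is also Tate along $s*O$. Sequence (2) and Lemma 2.1 show that $\mathcal F$ is Tate along $O$.

**Case 2: no $s$ raises $O$.** Then $\overline O$ is $G$-stable and Lemma 3.1 applies. We may assume $O\subset\overline Y$ and $c=\dim Y-\dim O>0$. By part (a) of that lemma, $\mathcal F|_S=\mathrm{IC}(Y\cap S,\mathcal L)$. Purity follows from part (b) and (H2).

The stalk at $x$ vanishes in degrees $\ge c$. The costalk at $x$ in $S$ vanishes in degrees $\le c$. So for $i<c$,
$$\mathcal H^i(\mathcal F)_x\cong H^i(S,\mathcal F)\cong H^i(S\setminus\{x\},\mathcal F).$$
Up to a Tate twist, the last group is dual to $H_c^{2c-i}(S\setminus\{x\},\mathrm{IC}(Y,\mathcal L^\vee))$.

The variety $S\setminus\{x\}$ is a finite union of $B_x^0$-orbits. Each lies in a $B$-orbit of dimension $>\dim O$. By induction and (H3), this compactly supported cohomology is Tate. This proves Theorem A. ∎

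## 4. Proof of Theorem B

Now $X$ is smooth, affine and spherical. Raising need not terminate in $LX$. Instead we raise every orbit into an explicit family of *dominant* orbits.

### 4.1. Finite-dimensional charts

We use the usual definition of sheaves on placid ind-schemes; see [BKV] and [CY1, Appendix A]. We recall what is needed.

Embed $X$ as a closed subvariety of a representation $V$. For a lattice $\Lambda\subset V(F)$, put $X_\Lambda=LX\cap\Lambda$. By Drinfeld's theorem [Dr, Theorem 6.3], each point of $X_\Lambda$ has an étale neighbourhood $Z\times\mathbb A^\infty$ with $Z$ of finite type. Call $Z$ a *chart*. We may always enlarge it to $Z\times\mathbb A^n$.

A finitely presented locally closed subset, its closure, and any finite étale cover of it are pulled back from sufficiently large charts. On such a chart, $\mathrm{IC}(Y,\mathcal L)$ is the sum of the intersection complexes of the irreducible components, each normalized in degree $0$.

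Suppose a morphism from $Z\times\mathbb A^\infty$ to a scheme of finite type is formally smooth at a point. It factors through some $Z\times\mathbb A^n$, and the induced morphism is smooth at the image of that point. Hence these complexes, and the Hodge structures on their stalks, are independent of choices and commute with formally smooth pullback.

**Lemma 4.1.**

*(a) Each orbit $Iy\subset X^\bullet(F)$ is locally closed and finitely presented in any $I$-stable $X_\Lambda$ containing it, and is smooth in charts. Its equivariant local systems correspond to representations of the finite group $\pi_0(I_y)$. This is the component group of the image of $I_y$ in the torus quotient of $I$.*

*(b) There are countably many $I$-orbits in $X^\bullet(F)$.*

*(c) Every point of a chart comes from a point of $X^\bullet(F)$. Every irreducible, $I$-stable, finitely presented closed subset of $X_\Lambda$ has a dense orbit contained in $X^\bullet(F)$.*

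*Proof.* (a) Let $G_1\subset I$ be the first congruence subgroup. The map $g\mapsto gy$ is smooth over $F$, so $G_1y$ is $t$-adically open in $X(F)$ by Hensel's lemma. For large $n$, the orbit $Iy$ is therefore the full preimage of the orbit of the image $y_n\in\Lambda/t^n\Lambda$.

Also $I_{y_n}\subset G_1I_y$, so $I_{y_n}$ and $I_y$ have the same image in the torus. Unipotent groups are connected. Thus $Iy$ is the inverse limit of the smooth orbits $Iy_n$ along affine-space bundles, and the assertions follow.

(b) Choose a complete toroidal embedding of $X^\bullet$. The complement $\Omega$ of its colours meets every $G$-orbit. By local structure, $\Omega$ is the product of a unipotent subgroup of $B$ and a toric variety [Ti, §29]. Hence the arcs in $\Omega$ with generic point in the open $B$-orbit form countably many $B(\mathfrak o)$-orbits.

For $y\in X^\bullet(F)$ and $g$ in a dense open subset of $G$, the point $gy$ is such an arc. So there are countably many $G(\mathfrak o)$-orbits.

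Let $H_y\subset G$ be the image of $G(\mathfrak o)_y$. It is algebraic, as in (a). The $I$-orbits in $G(\mathfrak o)y$ correspond to $B\backslash G/H_y$. We have just seen that countably many double cosets cover a dense open subset of $G$, so one of them is open. Thus $H_y$ is spherical and there are finitely many double cosets.

(c) The image of $\{z\}\times\mathbb A^\infty$ in $X_\Lambda$ is constructible, so it is defined by conditions modulo a power of $t$. It therefore meets the $t$-adically dense subset $X^\bullet(F)$. The second assertion follows from (b), because for irreducible $Z$ the set of complex points of $Z\times\mathbb A^\infty$ is not a countable union of proper closed subsets. ∎

From now on, *orbit* means an $I$-orbit in $X^\bullet(F)$.

Section 2 applies with $B$ replaced by $I$, and with $P_s$ the minimal parahoric subgroup of an affine simple reflection $s$. Indeed, by Lemma 4.1(b) the stabilizer $(P_s)_x$ has countably many orbits on $I\backslash P_s=\mathbb P^1$, hence finitely many. Take $\Lambda$ to be $P_s$-stable, and form $\widetilde{\mathcal F}$ and $\mathcal K$ using $\mathbb P^1\times Z\to Z$ for large charts $Z$.

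The strict supports of $\mathcal K$, and their generic local systems in each degree, are canonical and commute with smooth pullback. They therefore descend to $X_\Lambda$ and are $P_s$-equivariant. By Lemma 4.1(c), the supports are orbit closures. The remaining arguments of Section 2 take place in a chart, one irreducible component at a time. In particular, no global dimension function on $LX$ is needed.

For a reduced word $w=s_1\cdots s_r$ in the affine Weyl group, put $w*O=s_1*(\cdots(s_r*O))$. This is the orbit that is dense in $\overline{IwI\cdot O}$.

### 4.2. Dominant orbits

Let $X^\circ$ be the open $B$-orbit and $P$ its stabilizer. Local structure gives a Levi decomposition $P=U_P\rtimes L$ and a point $x_0$ fixed by $[L,L]$ such that
$$X^\circ\cong U_P\times A,\qquad A=Lx_0=T/T_0 .$$
Here $T\subset B\cap L$ is a maximal torus, and $B_{x_0}$ has image $T_0$ in $T$.

Let $\mathfrak a$ be the group of rational cocharacters of the centre of $L$ whose image in $A$ is integral. It surjects onto the cocharacter lattice of $A$. For $\lambda\in\mathfrak a$, choose $m$ with $m\lambda$ integral, and put
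$$\tau=t^{1/m},\qquad t^\lambda=(m\lambda)(\tau),\qquad x_\lambda=t^\lambda x_0\in A(F),\qquad A_\lambda=x_\lambda A(\mathfrak o).$$
For dominant $\lambda$, call $O_\lambda=Ix_\lambda$ a *dominant orbit*.

Let $\zeta$ be a primitive $m$-th root of unity and put $\theta=(m\lambda)(\zeta)\in T_0$. The substitution $y=t^\lambda z$ identifies $LX$ with the space of loops $z(\tau)$ in $X$ satisfying
$$\theta\, z(\zeta\tau)=z(\tau). \tag{3}$$

Let $I_\lambda$ be the Iwahori subgroup generated by $T(\mathfrak o)$ and the root subgroups $U_\alpha(t^n\mathfrak o)$, where $n\ge\langle\alpha,\lambda\rangle$ for $\alpha>0$ and $n>\langle\alpha,\lambda\rangle$ for $\alpha<0$. Thus $I_0=I$. Put $N_\lambda=U_P(F)\cap I_\lambda$.

**Lemma 4.2.** *Let $\eta,\lambda\in\mathfrak a$, with $\lambda-\eta$ dominant.*

*(a) $I_\eta x_\lambda=N_\eta\times A_\lambda$.*

*(b) Suppose $\eta$ is also dominant, and write $I_\eta=wIw^{-1}$ with $w$ in the affine Weyl group. Any reduced word for $w$ raises the orbit $w^{-1}I_\eta x_\lambda$ to $O_\lambda$, and every step has type U.*

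*Proof.* (a) The right side is the orbit of $x_\lambda$ under $I_\eta\cap B(F)$. By the Iwahori factorization, it suffices to show that it contains $ux_\lambda$ for $u$ in the negative unipotent part of $I_\eta$.

Since $\lambda-\eta$ is dominant, $t^{-\lambda}ut^\lambda\equiv1\pmod\tau$. So $t^{-\lambda}ux_\lambda$ is an arc through $x_0$, and lies in $X^\circ(\mathbb C[[\tau]])$. Multiplying by $t^\lambda$ gives
$$ux_\lambda\in N_\lambda\times A_\lambda\subset N_\eta\times A_\lambda .$$

(b) Put $O=w^{-1}I_\eta x_\lambda$. Since $\eta$ is dominant and central in $L$, we have $I/(I\cap I_\eta)=N_0/N_\eta$. By (a), the action map
$$IwI\times^IO=N_0\times^{N_\eta}(N_\eta\times A_\lambda)\longrightarrow O_\lambda$$
is bijective.

Write $w=sw'$ with $\ell(w')<\ell(w)$. Transitivity of $I$ and injectivity of the action map pass to $Iw'I\times^IO$. This space therefore maps bijectively onto an orbit $O'$, and $IsI\times^IO'\to O_\lambda$ is bijective.

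It follows that $O'\ne O_\lambda$, since otherwise the fibres would be affine lines. Also, for $x\in O'$, every point of $C$ except the base point corresponds to $O_\lambda$. So this step has type U. Conclude by induction on the length. ∎

Let $\mu\in\mathfrak a$ be the sum of the coroots of the roots of $U_P$. It pairs positively with each root of $U_P$. Lemma 4.2(b) with $\eta=n\mu$ gives:
$$\text{for dominant }\lambda,\text{ a reduced word for }t^{n\mu}\text{ raises }O_\lambda\text{ to }O_{\lambda+n\mu}\text{ by steps of type U.} \tag{4}$$

**Lemma 4.3.** *For every orbit $O$, the orbit $t^{n\mu}*O$ is dominant for all large $n$.*

*Proof.* Let $y\in O$. Since $X$ is affine, $X^\circ=\{f\ne0\}$ for some $B$-eigenfunction $f$. Since $I$ is Zariski dense in $G_F$, the valuation of $f(gy)$ is finite and constant for $g$ in a dense open subset $I^\circ\subset I$. So every regular function on $X^\circ$ has bounded poles on $I^\circ y$.

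After shrinking $I^\circ$, the $A$-coordinate of $I^\circ y$ lies in a single $A_\nu$. For large $n$, the cocharacter $\nu+n\mu$ is dominant and
$$t^{n\mu}I^\circ y\subset N_0\times A_{\nu+n\mu}=O_{\nu+n\mu}.$$
This orbit is therefore dense in $\overline{It^{n\mu}I\cdot O}$. ∎

### 4.3. Purity

**Proposition 4.4.** *Every orbit is pure.*

*Proof.* By Lemma 4.3 and Proposition 2.3, it suffices to treat a dominant orbit $O_\lambda$. Use the coordinate $z$ of (3), and define
$$S^\infty=\{y\in LX:\ z\in x_0+\tau^{-1}V[\tau^{-1}]\}.$$
This ind-scheme is formally smooth. Indeed, $X$ is smooth and affine, so lifts across a square-zero extension exist if we ignore (3). They form an affine space, and averaging over the cyclic group gives a lift satisfying (3).

The tangent space of $LX$ at $x_\lambda$ is the space of cyclic invariants in
$$\tau^{-1}T_{x_0}X[\tau^{-1}]\ \oplus\ T_{x_0}X[[\tau]].$$
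The invariants of the first summand form the tangent space of $S^\infty$. The invariants of the second lie in $\operatorname{Lie}(I)\cdot x_\lambda$. This holds because $\mathfrak b\to T_{x_0}X$ is surjective and, as $\lambda$ is dominant,
$$\operatorname{Ad}(t^\lambda)\mathfrak b[[\tau]]\cap\mathfrak g(F)\subset\mathfrak b[[t]].$$
So the action map $I\times S^\infty\to LX$ has formally smooth source and surjective differential at $(1,x_\lambda)$. It is therefore formally smooth at that point.

Given $Y$, choose $\Lambda=t^{-n}V(\mathfrak o)$ containing $Y$ and $x_\lambda$, and put $S=S^\infty\cap X_\Lambda$. This is an affine scheme of finite type. By base change, $I\times S\to X_\Lambda$ is formally smooth at $(1,x_\lambda)$. Hence $Y\cap S$, with its reduced structure, is smooth near $x_\lambda$, and
$$\mathrm{IC}(Y,\mathcal L)_{x_\lambda}\cong\mathrm{IC}(Y\cap S,\mathcal L)_{x_\lambda}.$$

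The $\mathbb G_m$-action $z(\tau)\mapsto z(c^{-1}\tau)$ contracts $S$ to $x_\lambda$. On $LX$ it is a loop rotation composed with a cocharacter of $T$, so it permutes the orbits.

In fact it preserves each orbit. For $y\in X^\bullet(F)$, countability shows that $c\cdot y$ lies in one orbit for all but finitely many $c$. The stabilizer of that orbit in $\mathbb G_m$ is then cofinite, hence is all of $\mathbb G_m$.

Thus $Y\cap S$ is stable under the contraction, and so is smooth everywhere. Apply (H2). ∎

### 4.4. The Tate property

We first treat closures of dominant orbits, using Theorem A.

**Proposition 4.5.** *For dominant $\lambda$, every $\mathrm{IC}(O_\lambda,\mathcal L)$ has Tate stalks along all orbits.*

*Proof.* Take the lattice $\Lambda=V(F)\cap t^\lambda V[[\tau]]$. Then $X_\Lambda$ is the scheme of arcs $z$ satisfying (3). Evaluation at $\tau=0$ gives a morphism
$$\mathrm{ev}:X_\Lambda\to X^\theta .$$
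It is formally smooth, by the averaging argument used above.

The open subset $(X^\circ)^\theta=U_P^\theta\times A$ of $X^\theta$ is a single orbit of $B^\theta$, a Borel subgroup of $(G^\theta)^0$. So the component of the smooth variety $X^\theta$ through $x_0$ is spherical for $(G^\theta)^0$. By Lemma 4.2(a),
$$I_\lambda x_\lambda=\mathrm{ev}^{-1}\big((X^\circ)^\theta\big).$$

The map $\mathrm{ev}$ is equivariant for the natural homomorphism $I_\lambda\to B^\theta$. The stabilizers of $x_\lambda$ and $x_0$ both have image $T_0$ in $T$, so they have the same component group. Hence every $I_\lambda$-equivariant intersection complex of $\overline{I_\lambda x_\lambda}$ is pulled back from $X^\theta$. By Theorem A it has Tate stalks.

Write $I_\lambda=wIw^{-1}$. We have shown that all the intersection complexes of the orbit $w^{-1}I_\lambda x_\lambda$ have Tate stalks. By Lemma 4.2(b), it remains to show that this property passes from $Y$ to $s*Y$ in a step of type U.

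In such a step the two stabilizers have the same component group, since their quotient is $C^\circ=\mathbb A^1$. So for each equivariant $\mathcal L'$ on $s*Y$ there is $\mathcal L$ on $Y$ such that the complex $\mathcal K$ attached to $\mathrm{IC}(Y,\mathcal L)$ restricts to $\mathcal L'$ on $s*Y$. Then $\mathrm{IC}(s*Y,\mathcal L')$ is a summand of $\mathcal K$. By (2) and Lemma 2.1, $\mathcal K$ has Tate stalks. ∎

Now suppose that some $\mathcal H^i\mathrm{IC}(Y,\mathcal L)$ is not Tate along some orbit. Choose $i$ minimal among all such examples. Call a pair of orbits $(Y,O)$ *bad* if, for some $\mathcal L$, the sheaf $\mathcal H^i\mathrm{IC}(Y,\mathcal L)$ is not Tate along $O$.

**Lemma 4.6.** *Suppose $(Y,O)$ is bad and $s$ raises $O$. Then $(Y,s*O)$ or $(s*Y,s*O)$ is bad. If the raising has type U, then $(s*Y,s*O)$ is bad.*

*Proof.* Assume that the raising has type U or that $(Y,s*O)$ is not bad. By Lemma 2.1, the last term of (2) is built from subquotients of $E^{i-1}(-1)$ and $E^i$. The first is Tate by minimality of $i$. The second is absent in type U, and otherwise is Tate by assumption. So $\mathcal H^i\mathcal K$ is not Tate along $O$, hence not along $s*O$.

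Thus $\mathcal H^{i-k_j}\mathrm{IC}(O_j,\mathcal V_j)$ is not Tate along $s*O$ for some $j$ with $0\le k_j\le i$. By Lemma 2.2(b) and minimality of $i$, the variation $\mathcal V_j$ is Tate. By (H3), the sheaf $\mathcal H^{i-k_j}\mathrm{IC}(O_j,\mathcal R_{O_j})$ is then not Tate along $s*O$.

Minimality forces $k_j=0$, and Lemma 2.2(a) gives $O_j=s*Y$. ∎

Start with any bad pair. Raise its second member to a dominant orbit by Lemma 4.3, skipping the letters that do not raise it. Lemma 4.6 gives a bad pair $(Y,O_\lambda)$.

By (4) and the last assertion of Lemma 4.6, the pair $(t^{n\mu}*Y,\ O_{\lambda+n\mu})$ is bad for every $n\ge0$. For large $n$ its first member is dominant, by Lemma 4.3. This contradicts Proposition 4.5.

So all stalks along orbits are Tate. They are pure by Proposition 4.4. By Lemma 4.1(c), every stalk at a point of $X(F)$ also occurs at a point of $X^\bullet(F)$. This proves Theorem B. ∎

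## 5. Consequences

### 5.1. Kazhdan–Lusztig bases

Let $X$ be as in Theorem A. Extend scalars to a cyclotomic field over which all irreducible equivariant local systems have rank one. For such a pair $\gamma=(Y_\gamma,\mathcal L_\gamma)$, put $d(\gamma)=\dim Y_\gamma$, and let $\gamma^\vee$ be the dual pair. Define
$$P_{\delta,\gamma}(q)=\sum_k\big[\mathcal H^{2k}\mathrm{IC}(\gamma)|_{Y_\delta}:\mathcal L_\delta\big]\,q^k\in\mathbb N[q].$$

Let $\mathscr M$ be the Grothendieck group of $B$-equivariant complexes with Tate stalks. It is free over $\mathbb Z[q^{\pm1}]$ on the classes $m_\gamma$ of the extensions by zero of the $\mathcal L_\gamma$, where $q$ acts by the twist $(-1)$. The operation $\mathcal F\mapsto\mathcal K$ defines $T_s+1$ in the usual Hecke action [MS].

**Corollary 5.1.** *Verdier duality defines an antilinear involution $\mathbb D$ of $\mathscr M$. The elements $c_\gamma=\sum_\delta P_{\delta,\gamma}m_\delta$ form the unique family satisfying:*

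- *$\mathbb Dc_\gamma=q^{-d(\gamma)}c_{\gamma^\vee}$;*
- *the coefficient of $m_\gamma$ in $c_\gamma$ is $1$;*
- *for $\delta\ne\gamma$, the coefficient of $m_\delta$ is a polynomial of degree $<(d(\gamma)-d(\delta))/2$.*

*The Kazhdan–Lusztig elements $\sum_yP_{y,w}T_y$ act on this basis with coefficients in $\mathbb N[q]$.*

*Proof.* By Theorem A, $\mathrm{IC}(\gamma)$ has Tate stalks and class $c_\gamma$. By triangularity, the twists of these objects generate the category, so it is stable under duality. The three properties follow from duality and (H1).

For uniqueness, take the difference of two such families. At a maximal orbit in its support, duality gives an identity $q^{e}p(q^{-1})=p'(q)$ with $\deg p,\deg p'<e/2$. This forces $p=p'=0$.

Finally, the convolution of $\mathrm{IC}(\gamma)$ with the intersection complex of a Schubert variety is pure and has Tate stalks. It is therefore a sum of objects $\mathrm{IC}(\delta)(-k)[-2k]$. ∎

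By Theorem B, the same definition of $P_{\delta,\gamma}$ records all local intersection cohomology along orbits in $LX$. This extends the affine Kazhdan–Lusztig–Vogan and relative Kostka–Foulkes polynomials of [CY1] to all smooth affine spherical varieties.

### 5.2. Formality

The Soergel–Lunts conjecture predicts that an equivariant derived category with finitely many orbits is determined by its Ext algebra. Known cases include toric varieties [Lu], complete symmetric varieties [Gu], flag varieties [Sc], symmetric varieties [SVW] and toroidal group embeddings [Jo].

**Corollary 5.2.** *Let $X$ be as in Theorem A, and let $P$ be a parabolic subgroup with $B\subset P\subset G$. Put $\mathcal I=\bigoplus_O\mathrm{IC}(O,\mathcal R_O)$, summed over the $P$-orbits. Then $\mathcal E=\operatorname{Ext}^*_P(\mathcal I,\mathcal I)$ vanishes in odd degrees. The category $D^b_P(X,\mathbb C)$ is equivalent to the category of perfect dg modules over $\mathcal E\otimes\mathbb C$ with zero differential.*

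*Proof.* First take $P=B$ and filter by orbits $j:Bx\hookrightarrow X$. The contribution of $Bx$ is computed by a spectral sequence starting from
$$\Big(H^*_{B_x^0}(\mathrm{pt})\otimes\operatorname{Hom}\big(\mathcal H^*(j^*\mathcal I)_x,\mathcal H^*(j^!\mathcal I)_x\big)\Big)^{\pi_0(B_x)}.$$
By Theorem A and its Verdier dual, this lies in even degrees, with weight equal to degree. So the same holds for $\mathcal E$. For general $P$, use the injection $\operatorname{Ext}_P\hookrightarrow\operatorname{Ext}_B$.

By the $\infty$-categorical six-functor formalism for mixed Hodge modules on stacks [Tu], $R\operatorname{Hom}_P(\mathcal I,\mathcal I)$ is an algebra in complexes of ind-mixed Hodge structures. Deligne's splitting is an exact tensor functor to graded complex vector spaces. It gives a dg algebra model $\bigoplus_w\mathcal A_w$ in which $\mathcal A_w$ has cohomology only in degree $w$.

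The subalgebra $\bigoplus_w\tau_{\le w}\mathcal A_w$ maps quasi-isomorphically both to this model and to its cohomology. So the model is formal. Since the summands of $\mathcal I\otimes\mathbb C$ generate $D^b_P(X,\mathbb C)$, the equivalence follows. ∎

### 5.3. Renner monoids

Let $M$ be a normal reductive monoid with unit group $G$ and Renner monoid $R$. It is spherical for $G\times G$. We use the following standard structure [Re].

- The $B\times B$-orbits are the $BrB$ for $r\in R$, and their stabilizers are connected. Order $R$ by inclusion of orbit closures.
- We have $BrB\cong\mathbb G_m^{\rho(r)}\times\mathbb A^{d(r)-\rho(r)}$, where $d(r)=\dim BrB$ and $\rho(r)=\dim Tr$.
- Each simple reflection $s$ of $W\times W$ acts on $R$. Either $sx=x$ and the orbit of $x$ is $P_s$-stable, or $x$ and $sx$ are related by a raising of type U.

We use the dimension $d$ rather than the word length of [Go], because the two can move in opposite directions. For $2\times2$ matrices, with $B$ upper triangular and $e=\operatorname{diag}(1,0)$, the word $es$ is longer than $e$, but $BesB$ has smaller dimension than $BeB$.

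Put $n_r=q^{d(r)-\rho(r)}(q-1)^{\rho(r)}$. Let $\mu(z,r)$ be the coefficient of $q^{(d(r)-d(z)-1)/2}$ in $P_{z,r}$.

**Corollary 5.3.** *We have $P_{r,r}=1$, and $P_{x,r}=0$ unless $x\le r$. For $x<r$, the following rules determine $P_{x,r}$ by descending induction on $d(x)$.*

*(a) If $sx>x$ and $sr\le r$, then $P_{x,r}=P_{sx,r}$.*

*(b) If $sx>x$ and $sr>r$, then*
$$P_{x,r}=P_{sx,sr}-qP_{sx,r}+\sum_{z<r,\ sz\le z}\mu(z,r)\,q^{(d(r)-d(z)+1)/2}\,P_{sx,z}.$$

*(c) If no $s$ raises $x$, then $P_{x,r}$ is the part of degree $<(d(r)-d(x))/2$ of*
$$-\sum_{x<z\le r}\frac{n_z}{n_x}\,P_{z,r}.$$

*Proof.* Let $\mathcal F=\mathrm{IC}(r)$. In case (a), $\mathcal F$ is $P_s$-equivariant.

In case (b), $\widetilde{\mathcal F}$ is not a pullback, so $\mathcal K[d(r)+1]$ is perverse. The complex $\mathrm{IC}(sr)$ occurs once in $\mathcal K$. Any other summand is a twist of $\mathrm{IC}(z)[-k]$, with $sz\le z$ and $k=d(r)-d(z)+1$. Its multiplicity is $\dim\mathcal H^k(\mathcal K)_z$. By (2), parity and (H1), this equals $\dim\mathcal H^{k-2}(\mathcal F)_z=\mu(z,r)$.

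By (2) and parity, the stalk of $\mathcal K$ at $sx$ has Poincaré polynomial $P_{x,r}+qP_{sx,r}$. Comparing with the decomposition gives (b).

In case (c), take the slice $S$ of Lemma 3.1. The stabilizer is connected and solvable, so the bundle in that lemma is Zariski locally trivial. Hence $S\cap BzB$ has weight polynomial $n_z/n_x$. By (H2), $R\Gamma_c(S,\mathcal F)$ is dual to $\mathcal F_x$, up to shift and twist. Taking weight polynomials gives
$$q^{d(r)-d(x)}P_{x,r}(q^{-1})=\sum_{x\le z\le r}\frac{n_z}{n_x}P_{z,r}(q).$$
The left side has no terms of degree $\le(d(r)-d(x))/2$, which proves (c). ∎

For example, for the singular $2\times2$ matrices at the origin, rule (c) gives $1+q$.

**Scope.** All results are over $\mathbb C$. We do not treat loop spaces of singular varieties. We also do not claim a recursion like Corollary 5.3 for every spherical variety: when $D$ meets two orbits, sequence (2) determines only the sum of two stalks.
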